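\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Singularities at a fixed boundary]{On the singularities of mean curvature flow at a fixed boundary: regularity, multiplicity and orientability}
\author{Claude}
\date{Autonomous unpublished manuscript}

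\begin{document}

\begin{abstract}
We determine the structure of the boundary tangent flows of an embedded mean curvature flow with fixed boundary, up to the first singular time, with no assumption on the boundary, the entropy or the curvature. In $\R^3$, such a tangent flow is either flat, or a smooth, connected, non-orientable shrinker of multiplicity one. In every dimension, orientable flows have only flat boundary tangent flows. As a consequence, an orientable surface in $\R^3$ cannot become singular at its boundary except by running into it.
\end{abstract}

\maketitle

\section{Introduction}

Under mean curvature flow (MCF), a hypersurface decreases its area as fast as possible, and it usually becomes singular in finite time. By Huisken's monotonicity formula \cite{Hu90}, the blow-ups at a singular point, called tangent flows, shrink self-similarly. A priori they are only integral varifolds, and the first questions about them are whether they are smooth and whether they have multiplicity one. For closed embedded surfaces in $\R^3$ both questions are settled. Ilmanen \cite{Il} proved smoothness and conjectured multiplicity one. The conjecture was proved by Bamler--Kleiner \cite{BK}, and Sun--Wang--Xue \cite{SWX} recently gave a second proof at the first singular time.

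For hypersurfaces with boundary one has to prescribe either a Neumann or a Dirichlet condition. In the Neumann case, reflection across the barrier is a basic tool \cite{Ed}. Scapin \cite{Sc} constructs multi-phase free boundary flows in a halfspace by doubling the data, working with the symmetric object, and cutting the result in half. The decisive point there is that the density of the double is even on the mirror. The aim of the present paper is to carry this scheme (double, halve, and count the sheets on the fixed set) over to the Dirichlet problem, and to answer with it the two questions above at a fixed boundary.

The flow with fixed boundary was studied by Huisken \cite{Hu89} for graphs, and weak solutions were constructed by Stuvard--Tonegawa \cite{ST} and White \cite{W21}. Boundary regularity is known where the flow is close to a single half-plane \cite{W05,W21,Ga}, and when the boundary lies on the boundary of a mean convex domain containing the flow \cite{St,W21}. For a general boundary, singularities do occur. In the work closest to ours, White \cite{W22} proved that \emph{if} a tangent flow at a boundary singularity is a smoothly embedded shrinker, then this shrinker is non-orientable. He also found an open set of surfaces in $\R^3$ which develop such singularities. To our knowledge, it was not known in general whether boundary tangent flows are smooth, whether a curved one can have higher multiplicity, or whether an orientable flow can have a curved one. An orientable surface might, for instance, converge to a double cover of a non-orientable shrinker.

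We work in the following setting.

\begin{assumption}\label{ass}
Let $n\ge2$ and $0<T<\infty$.
\begin{itemize}
\item[(A1)] $M$ is a compact smooth $n$-manifold with boundary, and $\{M_t\}_{t\in[0,T)}$ are the images of a smooth family of embeddings of $M$ in $\R^{n+1}$.
\item[(A2)] The normal velocity of $M_t$ is its mean curvature vector, and $\partial M_t=\Gamma$ does not depend on $t$.
\item[(A3)] $p$ is a point of $\Gamma$, and $L$ is the tangent space of $\Gamma$ at $p$.
\end{itemize}
\end{assumption}

Here are the main results in brief; precise versions are in Section \ref{sec:main}.

\begin{theorem}
Under Assumption \ref{ass} with $n=2$, every tangent flow at $(p,T)$ is either a half-plane bounded by $L$ together with $k\ge0$ copies of a plane containing $L$, or a smooth, connected, non-orientable shrinker with boundary $L$ and multiplicity one.
\end{theorem}

\begin{theorem}
Under Assumption \ref{ass}, if $M$ is orientable, then every tangent flow at $(p,T)$ is a static sum of an odd number of half-hyperplanes bounded by $L$. If moreover $n=2$, the flow is smooth near $(p,T)$ unless the surface runs into its own boundary there.
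\end{theorem}

\subsection{Strategy of the proof}
In place of the mirror reflection we use the half-turn $\sigma$ about $L$, as in the classical Schwarz principle. We straighten $\Gamma$ and glue each rescaled surface to its image under $\sigma$. The doubles have no boundary. They are only immersed and they do not move by mean curvature, so \cite{BK,SWX} do not apply to them. However, Ilmanen's curvature estimate and his decomposition into sheets \cite{Il} do apply. Halving the limit, we find that at all but a discrete set of points of $L$ it consists of exactly one half-sheet and some full sheets. Where the density of the double in \cite{Sc} is even, here the number of half-sheets is odd.

The second ingredient is a rigidity statement for shrinkers in $\R^3\setminus L$: such a shrinker is either connected or a union of half-planes. On a connected one the multiplicity is a constant, and the count along $L$ forces this constant to be one. The rigidity is proved by placing a stable surface between two components, as in Hoffman--Meeks \cite{HM} and Brendle \cite{Br}, and by means of the angle function around $L$. The use of this function at a boundary goes back to Hardt--Simon \cite{HS} and, for shrinkers, to White \cite{W22}. For orientable flows we apply it to the rescaled hypersurfaces rather than to their limit. This requires no regularity of the limit and works in every dimension.

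\subsection{Collisions with the boundary}
The interior of the surface can hit $\Gamma$, because the maximum principle does not apply at boundary points.

\begin{example}\label{ex}
Let $M_0\subset\R^3$ be the union of the unit disc in $\{x_3=0\}$ centered at $(\frac12,0,0)$ and of the sphere of radius $3$ centered at the origin. The disc does not move, and the sphere reaches its boundary at $p=(\frac32,0,0)$ at time $T=\frac{27}{16}$. The tangent flow is a half-plane together with a plane orthogonal to it.
\end{example}

This example and those of \cite{W22} show that both alternatives of the first theorem occur, and that collisions have to be allowed for in the second. Our results leave the following open at collision points. We do not determine whether $k\ge2$ is possible, or whether the half-plane can lie inside the plane; thus \emph{flat} tangent flows of higher multiplicity are not excluded there. We also do not decide whether the interior of a curved tangent flow can touch $L$ at isolated points. At every other boundary point of a flow in $\R^3$, smoothness, embeddedness and multiplicity one hold without exception (Corollary \ref{cor}).

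\section{Definitions, notations and main results}

We translate and rotate so that $p=0$ and $L=\{x_n=x_{n+1}=0\}$. We write $B_s(x)$ for open balls, $B_s=B_s(0)$, and $X=\R^{n+1}\setminus L$. On $X$ we use the polar coordinates $x_n+ix_{n+1}=re^{i\theta}$, with $\theta\in\R/2\pi\mathbb Z$. A \emph{half-hyperplane bounded by $L$} is a level set of $\theta$. We say that $\theta$ \emph{lifts} on a set if it has a continuous real valued determination there. The half-turn about $L$ is
\[
\sigma(x)=(x_1,\dots,x_{n-1},-x_n,-x_{n+1}).
\]

\subsection{Varifolds and shrinkers}
We refer to \cite{Si83} for varifolds, and in particular for Allard's compactness and regularity theorems, the constancy theorem and the Michael--Simon inequality. The varifold of an immersed hypersurface $N$ is $|N|$. For an integral varifold $V$, the weight is $\|V\|$ and the associated flat chain mod $2$ is $[V]$. Integrals over hypersurfaces are taken with respect to $\Ha^n$. We say that $N$ has \emph{area ratios at most $\Lambda$} if its area in every ball of radius $s$ is at most $\Lambda s^n$.

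Let $H$ be the mean curvature vector and $A$ the second fundamental form, and set
\[
\rho(x)=(4\pi)^{-n/2}e^{-|x|^2/4},\qquad \bv=H+\tfrac12x^\perp .
\]
A \emph{shrinker} is a hypersurface with $\bv=0$. Shrinkers are the minimal hypersurfaces of the analytic metric $\rho^{2/n}\delta_{ij}$. Hence they are analytic in the interior and obey the strong maximum principle and Hopf's boundary lemma. Since $\sigma$ is an isometry of this metric, a shrinker in $\R^3$ whose interior contains an interval of $L$ is $\sigma$-invariant near that interval (Schwarz reflection).

\subsection{Tangent flows and collision points}
The rescaled flow is $\Sigma_\tau=e^{\tau/2}M_{T-e^{-\tau}}$, with boundary $\Gamma_\tau=e^{\tau/2}\Gamma$.

\begin{definition}
A \emph{tangent varifold} at $(p,T)$ is an integral varifold $V$ such that $\Ha^n\llcorner\Sigma_{\tau_j}\to\|V\|$ for some $\tau_j\to\infty$.
\end{definition}

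Lemma \ref{lem:times} shows that every limit of these measures has this form. The tangent flows at $(p,T)$ are the flows obtained by dilating a tangent varifold by $\sqrt{-t}$, $t<0$. We call $(p,T)$ \emph{regular} if, in a neighborhood of $p$, the $M_t$ converge smoothly as $t\to T$ to an embedded hypersurface with boundary $\Gamma$.

\begin{definition}
We call $(p,T)$ a \emph{collision point} if there are $x_i\in M_{t_i}\setminus\Gamma$ with $(x_i,t_i)\to(p,T)$ and
\[
\frac{\dist(x_i,\Gamma)}{\dist_{M_{t_i}}(x_i,\Gamma)}\to0,
\]
where $\dist_{M_t}$ is the intrinsic distance, possibly infinite.
\end{definition}

A regular point is clearly not a collision point.

\subsection{Main results}\label{sec:main}

\begin{theorem}\label{thm:A}
Under Assumption \ref{ass} with $n=2$, let $V$ be a tangent varifold at $(p,T)$. Then one of the following holds.
\begin{itemize}
\item[(a)] $V=|\Pi|+k|P|$, where $\Pi$ is a half-plane bounded by $L$, $P$ is a plane containing $L$, and $k\ge0$ is an integer.
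\item[(b)] $V=|Y|$, where $Y$ is a connected, non-orientable, properly immersed shrinker, smooth up to its boundary. The boundary of $Y$ is mapped diffeomorphically onto $L$. The interior of $Y$ is embedded and meets $L$ in a closed discrete set $\mathcal T$. At each point of $\mathcal T$ the interior sheet is tangent to $L$ and transversal to the boundary sheet.
\end{itemize}
If $k\ge1$ in (a), or $\mathcal T\neq\emptyset$ in (b), then $(p,T)$ is a collision point.
\end{theorem}

\begin{theorem}\label{thm:B}
Under Assumption \ref{ass}, suppose that $M$ is orientable. Then every tangent varifold at $(p,T)$ is a finite sum $\sum m_i|\Pi_i|$, where the $\Pi_i$ are half-hyperplanes bounded by $L$, the $m_i$ are positive integers, and $\sum m_i$ is odd. In particular the Gaussian density at $(p,T)$ belongs to $\{\frac12,\frac32,\frac52,\dots\}$, and $(p,T)$ is regular if it is less than $\frac32$.
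\end{theorem}

\begin{corollary}\label{cor}
Under Assumption \ref{ass} with $n=2$, suppose that $(p,T)$ is not a collision point. Then every tangent varifold at $(p,T)$ is a smooth, connected, properly embedded shrinker with boundary $L$ and multiplicity one. If $M$ is orientable, then $(p,T)$ is regular.
\end{corollary}

\section{Preliminaries}

\subsection{Known results}
Besides the classical theory, we use the following four facts.

\begin{itemize}
\item[(K1)] \emph{Convergence mod $2$} \cite{W09}. Let integral varifolds $V_j$ converge to $V$ with locally uniformly bounded first variations. If the boundaries $\partial[V_j]$ converge as flat chains mod $2$, then $[V_j]\to[V]$.

\item[(K2)] \emph{Local Gauss--Bonnet estimate} \cite[Theorem 3]{Il}. If an orientable surface $N$ of genus at most $g$ is properly immersed in $B_{2R}\subset\R^3$, without boundary and with area ratios at most $\Lambda$, then
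\[
\int_{N\cap B_R}|A|^2\le 2\int_N|H|^2+C(g+\Lambda).
\]

\item[(K3)] \emph{Simon's lemma} \cite{Si93}, in the form of \cite[Corollary 11]{Il}. Given $\Lambda,\delta>0$ there is $\eps>0$ with the following property. Let $N$ be a surface without boundary, properly immersed in $B_s(q)\subset\R^3$, with area ratios at most $\Lambda$ and $\int_N|A|^2\le\eps$. If $x\in N$ and $B_{2t}(x)\subset B_s(q)$, then the component of $N\cap B_t(x)$ through $x$ is embedded, and its area lies between $(1-\delta)\pi t^2$ and $(1+\delta)\pi t^2$.

\item[(K4)] \emph{Local regularity at the boundary} \cite{W05,W21}. If some tangent varifold at $(p,T)$ is a half-hyperplane of multiplicity one, then $(p,T)$ is regular.
\end{itemize}
For an immersed surface, components are always taken in the domain of the immersion.

\subsection{Monotonicity and choice of times}

\begin{lemma}\label{lem:mono}
The $M_t$ have area ratios at most $\Lambda$, with $\Lambda$ independent of $t$. The Gaussian density $\Theta=\lim_{\tau\to\infty}\int_{\Sigma_\tau}\rho$ exists, and
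\begin{equation}\label{e:diss}
\int^\infty\!\int_{\Sigma_\tau}|\bv|^2\rho\,d\tau<\infty .
\end{equation}
If $n=2$, then also
\begin{equation}\label{e:globalGB}
\int^\infty e^{-\tau}\int_{\Sigma_\tau}|A|^2\,d\tau<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho_{y,s}$ be the $n$-dimensional backward heat kernel centered at $(y,s)$, and let $\mathbf n$ be the outer conormal of $M_t$. Huisken's computation gives
\[
\frac d{dt}\int_{M_t}\rho_{y,s}=-\int_{M_t}\Big|H+\frac{(x-y)^\perp}{2(s-t)}\Big|^2\rho_{y,s}+\int_\Gamma\frac{(x-y)\cdot\mathbf n}{2(s-t)}\rho_{y,s}.
\]
Denote by $(\cdot)^N$ the projection on the normal space of $\Gamma$ at $x$. The time integral of the absolute value of the last term is at most
\[
C\int_\Gamma\frac{|(x-y)^N|}{|x-y|^n}\,d\Ha^{n-1}(x).
\]
If $y'$ is a point of $\Gamma$ nearest to $y$, then $|(x-y)^N|\le|y-y'|+C|x-y'|^2$ and $3|x-y|\ge|y-y'|+|x-y'|$. So this integral is bounded independently of $y$. Integrating from time $0$ with arbitrary $(y,s)$ gives the area ratio bound. The choice $(y,s)=(0,T)$ gives \eqref{e:diss} and the existence of $\Theta$.

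If $n=2$, the geodesic curvature of $\Gamma$ in $M_t$ is bounded by its curvature in space. By Gauss--Bonnet, $\int_{M_t}|A|^2\le\int_{M_t}|H|^2+C$. Since $\int_0^T\!\int_{M_t}|H|^2\le\Ha^2(M_0)$ and $dt=e^{-\tau}d\tau$, we obtain \eqref{e:globalGB}.
\end{proof}

\begin{lemma}\label{lem:times}
Suppose that $\Ha^n\llcorner\Sigma_{\tau_j}\to\mu$ with $\tau_j\to\infty$. There are $\tau_j'\in[\tau_j,\tau_j+1]$ such that $\Sigma_j=\Sigma_{\tau_j'}$ satisfies
\begin{equation}\label{e:good}
\int_{\Sigma_j}|\bv|^2\rho\to0,\qquad\text{and, if $n=2$,}\qquad e^{-\tau_j'}\int_{\Sigma_j}|A|^2\to0 .
\end{equation}
Moreover $|\Sigma_j|$ converges to an integral varifold $V$ with $\|V\|=\mu$. It has generalized mean curvature $-x^\perp/2$ in $X$, and
\[
\|V\|(L)=0,\qquad \int\rho\,d\|V\|=\Theta,\qquad \partial[V]=[L].
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:mono} provides times satisfying \eqref{e:good}. For $\varphi\in C^1_c(\R^{n+1})$,
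\[
\frac d{d\tau}\int_{\Sigma_\tau}\varphi\rho=\int_{\Sigma_\tau}(\bv\cdot\nabla\varphi-\varphi|\bv|^2)\rho+\frac12\int_{\Gamma_\tau}\varphi\rho\;x\cdot\mathbf n ,
\]
and $|x\cdot\mathbf n|\le Ce^{-\tau/2}|x|^2$ on $\Gamma_\tau$. By \eqref{e:diss}, the integral of the right-hand side over $[\tau_j,\tau_j']$ tends to zero. Hence $\Ha^n\llcorner\Sigma_j\to\mu$.

The boundaries $\Gamma_j=\partial\Sigma_j$ converge smoothly to $L$, so the first variations are locally bounded. Allard's compactness theorem gives $V$, and \eqref{e:good} identifies its mean curvature. The first two identities follow from the area ratio bound, and the third from (K1).
\end{proof}

From now on we fix $V$ and a sequence $\Sigma_j$ as in Lemma \ref{lem:times}, and we pass to subsequences freely.

\subsection{The angle function}
For $R\ge4$ let $K_R=\{|x|\le R,\ r\ge1/R\}$. Choose $\eta_R\in C_c^\infty(\operatorname{int}K_R)$ with $0\le\eta_R\le1$, $\eta_R=1$ on $K_{R/2}$, and $r|\nabla\eta_R|\le C$. By dominated convergence, every measure $\mu$ on $X$ with $\int\rho\,d\mu<\infty$ satisfies
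\begin{equation}\label{e:cut}
\lim_{R\to\infty}\int\big(r|\nabla\eta_R|+r^2|\nabla\eta_R|^2\big)\rho\,d\mu=0 .
\end{equation}

\begin{lemma}\label{lem:angle}
Let $\Sigma$ be a hypersurface without boundary, properly embedded in $\operatorname{int}K_R$, on which $\theta$ has a lift $\vartheta$. For every bounded, nondecreasing Lipschitz function $\phi$,
\[
\int_\Sigma\eta_R\,\phi'(\vartheta)\,r^2|\nabla^\Sigma\theta|^2\rho\le\|\phi\|_\infty\int_\Sigma r\big(|\nabla\eta_R|+\eta_R|\bv|\big)\rho .
\]
\end{lemma}

\begin{proof}
The field $Z=r^2\nabla\theta$ generates the rotations about $L$. Thus $\Div_\Sigma Z=0$, $Z\cdot x=0$ and $|Z|=r$. For a compactly supported Lipschitz function $f$ on $\Sigma$, the divergence theorem applied to $f\rho Z$ gives
\[
\int_\Sigma(\nabla^\Sigma f\cdot Z)\rho=-\int_\Sigma f\,(\bv\cdot Z)\rho .
\]
Take $f=\eta_R\,\phi(\vartheta)$.
\end{proof}

\begin{lemma}\label{lem:link}
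Let $Y$ be an oriented hypersurface with boundary, properly immersed in $\R^{n+1}$. Let $\gamma$ be a loop in the interior of $Y$ which contains no multiple point of the immersion. Then the linking number of $\gamma$ with $\partial Y$ is zero.
\end{lemma}

\begin{proof}
Push $\gamma$ slightly along the unit normal of $Y$. The resulting loop is disjoint from $Y$, so its intersection number with $Y$ vanishes. Up to sign, this number is the linking number of $\gamma$ with $\partial Y$.
\end{proof}

\section{Flatness of the limit of an orientable flow}

\begin{proposition}\label{prop:flat}
If $M$ is orientable, then $V$ is a finite sum of half-hyperplanes bounded by $L$, with integer multiplicities.
\end{proposition}

\begin{proof}
\textbf{Step 1: the angle lifts.} Fix $R$. For large $j$, $\Gamma_j$ is disjoint from $K_R$. Moreover, the circle $\{x\in L^\perp: r=1\}$, which generates $H_1(K_R)$, has linking number $\pm1$ with $\Gamma_j$. Hence, for a loop in $K_R$, the winding number around $L$ equals the linking number with $\Gamma_j$ up to sign. By Lemma \ref{lem:link}, $\theta$ has a lift $\vartheta$ on $\Sigma_j\cap\operatorname{int}K_R$.

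\smallskip
\textbf{Step 2: most of the area has its angle in a set of bounded length.} We have no bound on the oscillation of $\vartheta$, and we make up for this with the Sobolev inequality. Fix a compact set $K\subset X$ and $\zeta\in C_c^\infty(X;[0,1])$ with $\zeta=1$ on $K$. Let $R$ be so large that $\spt\zeta\subset K_{R/2}$. For $i\in\mathbb Z$ put
\[
f_i=\zeta\,(1-|\vartheta-i|)_+,\qquad b_i=\int_{\Sigma_j}|\nabla^{\Sigma_j}f_i|+f_i|H| .
\]
In the rest of the proof, $C$ denotes constants which depend on $\zeta$ but not on $R$, $j$ or the number $\delta$ below. Since $|\nabla\theta|=1/r$, we have $\sum_ib_i\le C$ for large $j$. Given $\delta>0$, the set
\[
J=\bigcup_{b_i\ge\delta}[i-1,i+1]
\]
therefore has length at most $C/\delta$. At a point of $\Sigma_j\cap K$ where $\vartheta\notin J$, we have $f_i\ge\frac12$ for some $i$ with $b_i<\delta$. By the Michael--Simon inequality,
\begin{equation}\label{e:bad}
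\Ha^n(\Sigma_j\cap K\cap\{\vartheta\notin J\})\le C\sum_{b_i<\delta}\int_{\Sigma_j}f_i^{\frac n{n-1}}\le C\sum_{b_i<\delta}b_i^{\frac n{n-1}}\le C\delta^{\frac1{n-1}} .
\end{equation}

\smallskip
\textbf{Step 3: the tangent planes of $V$.} Apply Lemma \ref{lem:angle} with $\phi(s)=\int_{-\infty}^s\chi_J$, so that $\|\phi\|_\infty\le C/\delta$. Using \eqref{e:good}, \eqref{e:bad} and $r|\nabla^{\Sigma_j}\theta|\le1$, we get
\[
\limsup_{j\to\infty}\int_{\Sigma_j\cap K}r^2|\nabla^{\Sigma_j}\theta|^2\rho\le C\delta^{\frac1{n-1}}+\frac C\delta\int r|\nabla\eta_R|\rho\,d\|V\| .
\]
Let $R\to\infty$, using \eqref{e:cut}, and then $\delta\to0$. As $K$ is arbitrary, the tangent plane of $V$ is $(\nabla\theta)^\perp$ at $\|V\|$-almost every point.

\smallskip
\textbf{Step 4: conclusion.} The plane $(\nabla\theta)^\perp$ contains $x$, so $V$ is stationary in $X$. Test the first variation with $fe_1,\dots,fe_{n-1}$ and $f\nabla r$, for $f\in C_c^1(X)$. Since $\nabla r$ is constant along the level sets of $\theta$, we find
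\[
\int\partial_{x_l}f\,d\|V\|=0\quad(l\le n-1),\qquad\int\partial_rf\,d\|V\|=0 .
\]
Hence $\|V\|=dx_1\cdots dx_{n-1}\,dr\otimes\lambda$ in $X$, for a finite measure $\lambda$ on the circle. The density of $\|V\|$ at $x\in X$ is $\lambda(\{\theta(x)\})$, and it is a positive integer almost everywhere. So $\lambda$ consists of finitely many atoms of integer mass. Finally, $\|V\|(L)=0$.
\end{proof}

\section{Doubling across the boundary and the count of sheets}

In this section and the next, $n=2$.

\subsection{The doubled surfaces}
If $N$ is a surface with boundary in $L$, its \emph{double} $\widehat N$ is obtained by gluing two copies of $N$ along the boundary and mapping the second copy to $\R^3$ by $\sigma$. We call the common boundary the \emph{seam}.

\begin{lemma}\label{lem:double}
There are $R_j\to\infty$ and properly embedded surfaces $N_j\subset B_{R_j}$ with $\partial N_j=L\cap B_{R_j}$ such that:
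\begin{itemize}
\item[(i)] $N_j$ is the image of a part of $\Sigma_j$ under a map which is $C^1$-close to the identity, with an error tending to zero on bounded sets; in particular $|N_j|\to V$;
\item[(ii)] the doubles $\widehat N_j$ are smooth, properly immersed surfaces without boundary, with uniformly bounded area ratios;
\item[(iii)] for every $R$,
\[
\int_{\widehat N_j\cap B_R}|\bv|^2\to0,\qquad\limsup_{j\to\infty}\int_{\widehat N_j\cap B_R}|A|^2<\infty .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Phi$ be a diffeomorphism between neighborhoods of $0$ which takes $\Gamma$ onto $L$, with $\Phi(0)=0$ and $D\Phi(0)=\mathrm{id}$. Put $\kappa_j=e^{-\tau_j'/2}$ and $\Phi_j(x)=\kappa_j^{-1}\Phi(\kappa_jx)$. Let $N_j=\Phi_j(\Sigma_j)\cap B_{R_j}$, where $R_j=c/\kappa_j$ and $c$ is small. On $B_R$ we have $|D\Phi_j-\mathrm{id}|+|D^2\Phi_j|\le C_R\kappa_j$. So $\Phi_j$ changes $\bv$ by at most $C_R\kappa_j(1+|A|)$, and \eqref{e:good} gives $\int_{N_j\cap B_R}|\bv|^2\to0$.

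Next we make the double smooth. Since $N_j$ is embedded, in a thin tube around $L$ it has the form $\{\theta=\vartheta(x_1,r)\}$, with $\vartheta$ smooth up to $r=0$. Let $\chi$ be smooth, with values in $[0,1]$, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. Replace $\vartheta(x_1,r)$ by $\vartheta(x_1,r\chi(r/\eps))$. For fixed $j$ and $\eps\to0$, this changes the surface by $O(\eps)$ in $C^1$, on a set of area $O(\eps)$, and its curvature stays bounded. So for $\eps=\eps_j$ small enough, the surface remains embedded and the estimates above persist. Near $L$, the new $N_j$ is ruled by segments orthogonal to $L$, and $\sigma$ prolongs these segments. Hence $\widehat N_j$ is smooth.

As $\sigma$ is a linear isometry, $|\bv|$ is the same on the two copies. This proves (i), (ii) and the first part of (iii). In particular $\int_{\widehat N_j\cap B_{2R}}|H|^2$ is bounded. The surface $\widehat N_j$ is diffeomorphic to an open subset of the abstract double of $M$, so its orientation cover has bounded genus. The last estimate follows by applying (K2) to this cover.
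\end{proof}

\subsection{Halving the limit}

\begin{proposition}\label{prop:sheets}
The set $S=\spt\|V\|\setminus L$ is a smooth shrinker, properly embedded in $X$. The multiplicity of $V$ is locally constant on $S$, and $\int_{S\cap B_R}|A|^2<\infty$ for every $R$. Moreover, there is a closed discrete set $Q\subset\R^3$ such that, near every $q\in L\setminus Q$,
\begin{equation}\label{e:count}
V=|D^+|+k|D'| ,
\end{equation}
where:
\begin{itemize}
\item[(i)] $D^+$ is one of the two closed halves into which $L$ cuts a smooth $\sigma$-invariant shrinker disc $D$;
\item[(ii)] $k\ge0$ is an integer; if $k\ge1$, then $D'$ is a smooth shrinker disc through $q$, the half-disc $D^+$ lies weakly on one side of $D'$, and either $D^+\subset D'$ or $T_qD\ne T_qD'$;
\item[(iii)] if $k\ge1$, then $(p,T)$ is a collision point.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1: sheets of the double.} Let $\delta$ be small compared with the constant in Allard's regularity theorem, and let $\eps$ be given by (K3). By Lemma \ref{lem:double}, the measures $|A|^2\Ha^2\llcorner\widehat N_j$ subconverge to a Radon measure $\omega$. Let $Q=\{q:\omega(\{q\})\ge\eps\}$.

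Fix $q\notin Q$. For some $s>0$ and all large $j$, (K3) applies to $\widehat N_j$ in $B_s(q)$. Fix a small $t<s/8$, with $t<r(q)$ if $q\notin L$. By (K3) and the area bound, only boundedly many components of $\widehat N_j\cap B_t(q)$ meet $B_{t/2}(q)$. Along a subsequence, each of them either stays at a definite distance from $q$ or contains points converging to $q$. We call those of the second kind \emph{sheets}.

By (K3), a sheet has area at most $(1+2\delta)\pi t^2$ for large $j$. It subconverges to an integral varifold with mean curvature $-x^\perp/2$. By the lower bound in (K3), it also converges locally in the Hausdorff sense to the support of this varifold, which therefore contains $q$. By Allard's theorem, the limit is a smooth shrinker disc of multiplicity one in a small ball $B$ centered at $q$. We take $B$ so small that, for large $j$, it meets no components other than the sheets.

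\smallskip
\textbf{Step 2: the sheet through the seam.} Let $q\in L\setminus Q$. Exactly one sheet contains the seam. It is invariant under the exchange of the two copies, so its limit $D$ is $\sigma$-invariant and contains $L\cap B$. The map $\sigma$ exchanges the two halves of $D$. The part of this sheet in the first copy is connected, and it subconverges to an integral varifold $W$ with
\[
W+\sigma_\sharp W=|D|\quad\text{in }B .
\]
By the constancy theorem, $W$ has constant integer multiplicity on each half of $D$. These two integers add up to one. Hence $W=|D^+|$ for one of the halves.

Every other sheet lies entirely in one of the two copies. We call those in the first copy \emph{full sheets}. If $q\notin L$, all sheets in the first copy are called full. In $B$, the varifold $V$ is the sum of the limits of the full sheets, plus $|D^+|$ if $q\in L$.

\smallskip
\textbf{Step 3: the limits do not cross.} Let $D_j'$ be a full sheet with limit $D'$. It is connected and properly embedded in $B_t(q)$, so it divides this ball into two regions. Any other full sheet, and also the half-sheet of Step 2, is connected and disjoint from $D_j'$, because $N_j$ is embedded. So it lies in one of the two regions, say $E_j$.

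Along a subsequence $E_j\to E$ in $L^1$. By (K1), $E$ has boundary $[D']$ in $B$, so $E\cap B$ is one side of $D'$. By the Hausdorff convergence of $D_j'$, compact subsets of the other side are eventually disjoint from $E_j$. Hence the limit of the other sheet lies weakly on one side of $D'$.

All the limits contain $q$. By the strong maximum principle, the limits of all full sheets coincide near $q$. If $q\in L$ and $T_qD=T_qD'$, Hopf's lemma gives $D^+\subset D'$. This proves \eqref{e:count}, (i) and (ii). It also shows that $S\setminus Q$ is a smooth embedded shrinker with locally constant multiplicity.

If $k\ge1$, a full sheet contains points $x_j\to q\in L$. Their intrinsic distance to $\partial N_j$ is at least $t/2$ for large $j$. By Lemma \ref{lem:double}(i), this proves (iii).

\smallskip
\textbf{Step 4: the points of $Q\setminus L$.} The integral of $|A|^2$ is lower semicontinuous under varifold convergence \cite{Hut}. Hence $\int_{(S\setminus Q)\cap B_R}|A|^2<\infty$. Near $q\in Q\setminus L$ we can therefore apply Lemma \ref{lem:isolated}. The annuli given by that lemma are embedded, so each has $d=1$ and extends to a smooth disc through $q$. Two different discs would meet only at $q$, which the strong maximum principle forbids. So $S$ is smooth at $q$, and the multiplicity is constant near $q$.
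\end{proof}

\section{Shrinkers in the complement of a line}

\begin{proposition}\label{prop:frankel}
Let $S$ be a smooth shrinker without boundary, properly embedded in $X=\R^3\setminus L$, with $\int_S\rho<\infty$. Then either $S$ is a finite union of half-planes bounded by $L$, or $S$ is connected and $\theta$ does not lift on $S$.
\end{proposition}

\begin{proof}
\textbf{Step 1: a component on which $\theta$ lifts is a half-plane.} Apply Lemma \ref{lem:angle} to the component with $\phi=\arctan$, and let $R\to\infty$. By \eqref{e:cut}, $\theta$ is constant. The component is then open and closed in a half-plane, so it is equal to it.

\smallskip
\textbf{Step 2: a stable shrinker is a half-plane.} Let $N$ be a connected two-sided shrinker without boundary, properly immersed in $X$, with $\int_N\rho<\infty$. Suppose that it is stable for the Gaussian area, that is (see \cite{CM})
\[
\int_N\big(|A|^2+\tfrac12\big)f^2\rho\le\int_N|\nabla^Nf|^2\rho\qquad\text{for all }f\in C_c^1(N).
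\]
The operator $\mathcal L=\Delta_N-\frac12x\cdot\nabla^N$ satisfies $\mathcal Lx_l=-\frac12x_l$. The real part of the identity $e^{-i\theta}\mathcal L(re^{i\theta})=-\frac12r$ reads
\[
\mathcal Lr=r|\nabla^N\theta|^2-\tfrac12r .
\]
Taking $f=r\eta_R$ and integrating by parts, we obtain
\[
\int_N\big(|A|^2+|\nabla^N\theta|^2\big)r^2\eta_R^2\,\rho\le\int_Nr^2|\nabla\eta_R|^2\rho .
\]
By \eqref{e:cut}, $\theta$ is constant on $N$. So the image of $N$ is a half-plane bounded by $L$.

\smallskip
\textbf{Step 3: the disconnected case.} Suppose that $S$ is disconnected. There is an arc in $X$ whose endpoints lie on different components of $S$ and whose interior avoids $S$. Let $S_1$ be the component containing the first endpoint, and let $U$ be the component of $X\setminus S$ containing the interior of the arc.

Cutting $X$ along $S$, we complete $U$ to a connected manifold with boundary $\overline U$. It is properly immersed in $X$, and its boundary covers part of $S$ at most twice. Write $\partial\overline U=F_1\cup F_2$, where $F_1$ is the part lying over $S_1$. Both $F_1$ and $F_2$ are nonempty. Attach thin open collars $C_1$ and $C_2$ along $F_1$ and $F_2$. This gives a connected open manifold $U^+$, locally diffeomorphic to $X$, on which we use the metric $\rho\,\delta_{ij}$.

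Minimize the perimeter in $U^+$ among the sets which contain $C_1$ and are disjoint from $C_2$. The competitor $C_1$ has perimeter at most $2\int_S\rho$. By local compactness in $BV$ and lower semicontinuity, a minimizer $E$ exists. Its boundary is nonempty, because $U^+$ is connected. Since the obstacles are smooth, $\partial E$ is an embedded $C^{1,\alpha}$ surface \cite{Ta}, and it is smooth and minimal inside $U$.

Near a point where it touches $\partial\overline U$, the surface $\partial E$ is a nonnegative graph over $\partial\overline U$. It may be pushed into $U$, so it is a weak supersolution of the minimal surface equation. As $\partial\overline U$ is minimal, the strong maximum principle shows that the two surfaces coincide near that point.

Let $N$ be a component of $\partial E$. We have shown that $N$ is a smooth two-sided shrinker, which either lies in $U$ or is a component of $\partial\overline U$. In both cases it minimizes the Gaussian area under compactly supported deformations to at least one side. The stability inequality is unchanged when $f$ is replaced by $|f|$, so $N$ is stable.

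By Step 2, the image of $N$ is a half-plane $\Pi$, which is either disjoint from $S$ or a component of $S$. Since $\theta$ lifts on $X\setminus\Pi$, Step 1 shows that every component of $S$ is a half-plane. There are finitely many of them, because $\int_S\rho<\infty$.
\end{proof}

\section{Conclusions}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Proposition \ref{prop:flat}, $V=\sum m_i|\Pi_i|$. By Lemma \ref{lem:times}, $\partial[V]=[L]$, so $\sum m_i$ is odd. Moreover $\Theta=\frac12\sum m_i$. If $\Theta<\frac32$, then $V$ is a single half-hyperplane and (K4) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $S$ and $Q$ be as in Proposition \ref{prop:sheets}, and apply Proposition \ref{prop:frankel} to $S$.

Suppose first that $S$ is a union of half-planes, and consider \eqref{e:count} at one point of $L\setminus Q$. The connected set $D^+\setminus L$ lies in one half-plane $\Pi$. If $k\ge1$, the analytic disc $D'$ lies in one plane $P\supset L$. The multiplicity of $V$ is constant on each half-plane, so $V=|\Pi|+k|P|$ everywhere. This is (a), and the statement on collisions is Proposition \ref{prop:sheets}(iii).

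From now on $S$ is connected and $\theta$ does not lift on it. In particular $V=m|S|$ for an integer $m\ge1$.

\smallskip
\textbf{Step 1: multiplicity one.} Let $q\in L\setminus Q$. Suppose that $k\ge1$ and $D^+\subset D'$ in \eqref{e:count}. Then $V$ has multiplicity $k+1$ on one half of $D'$ and $k$ on the other, which is impossible. So either $k=0$, or $D^+$ is transversal to $D'$ and lies on one side of it. In both cases $V$ has multiplicity one on $D^+\setminus L$ near $q$. Hence $m=1$, and then $k\le1$.

\smallskip
\textbf{Step 2: the structure along $L\setminus Q$.} We claim that every $q\in L$ has a neighborhood in which
\begin{equation}\label{e:star}
\overline S=D^+\qquad\text{or}\qquad\overline S=D^+\cup D'\ \text{ with }\ D^+\cap D'=\{q\}.
\end{equation}
Here $D^+$ is a half of a smooth $\sigma$-invariant shrinker disc, and $D'$ is a smooth shrinker disc, tangent to $L$ and transversal to $D^+$ at $q$.

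Let $q\notin Q$ and $k=1$. The disc $D'$ is tangent to $L$, because $L\subset D^+$ lies on one side of it. By analyticity, either $q$ is isolated in $D'\cap L$, which gives \eqref{e:star}, or $D'$ contains an interval of $L$ around $q$. In the second case, $D'$ is $\sigma$-invariant by Schwarz reflection. Then $S$ and $\sigma(S)$ share an open set. Both are connected, analytic and properly embedded in $X$, so $S=\sigma(S)$. It follows that $\sigma(D^+)\subset\overline S=D^+\cup D'$ near $q$, which contradicts the transversality of $D$ and $D'$.

\smallskip
\textbf{Step 3: the points of $L\cap Q$.} Let $q\in L\cap Q$, and work in a small punctured ball around $q$ containing no other point of $Q$. By Step 2, $\overline S$ is there the image of a properly immersed surface $Y^\circ$. Its interior is injectively immersed, and its boundary consists of the two rays $L_\pm$ of $L\setminus\{q\}$. The double of $Y^\circ$ is a smooth shrinker without boundary, with finite total curvature and bounded area ratios. So Lemma \ref{lem:isolated} applies to it.

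The intersection of $Y^\circ$ with a small sphere around $q$ is a compact one-dimensional manifold with two boundary points. Therefore $Y^\circ$ consists, near $q$, of one half-annulus $Y_0$ and possibly some annuli. The annuli are embedded, so they extend to smooth discs through $q$. By the strong maximum principle there is at most one such disc, which we call $D'$.

The double of $Y_0$ is a $d$-valued graph over a plane $P$, and $P\supset L$ because the double contains $L_\pm$. The projection of $Y_0$ to $P$ turns through the angle $d\pi$, starting on $L_+$ and ending on $L_-$. So $d$ is odd.

Suppose that $d\ge3$. The first and third half-turns of $Y_0$ are graphs of functions $u_1$ and $u_3$ over the same half-disc of $P$. By Lemma \ref{lem:isolated}, these functions are $C^{1,\alpha}$ on the closed half-disc, and they vanish at $q$ together with their gradients. The two graphs are disjoint over the open half-disc, so $u=u_3-u_1$ has a strict sign there. Moreover $u$ solves a uniformly elliptic equation
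\[
\Div(a\nabla u)+b\cdot\nabla u+cu=0,
\]
with $a$ H\"older continuous and $b,c$ bounded. Hopf's lemma holds for such equations (see \cite{FG} and \cite{HS}) and gives $\nabla u(q)\ne0$. This is a contradiction.

Hence $d=1$, and $Y_0\cup\{q\}$ is a half $D^+$ of a smooth $\sigma$-invariant disc. If $D'$ is present, the connected set $D^+\setminus L$ is disjoint from it, so $D^+$ lies on one side of it. Then $D'$ is tangent to $L$, and it is transversal to $D^+$ by Hopf's lemma. By Step 2, $D'$ contains no interval of $L$, so $q$ is isolated in $D'\cap L$. This proves \eqref{e:star} for all $q\in L$.

\smallskip
\textbf{Step 4: non-orientability.} By \eqref{e:star}, $\overline S$ is the image of a connected, properly immersed surface $Y$ with the properties listed in (b), apart from non-orientability. The set $\mathcal T$ consists of the points where the second alternative of \eqref{e:star} holds. If $Y$ were orientable, then by Lemma \ref{lem:link} every loop in $S$ would have winding number zero around $L$. So $\theta$ would lift on $S$, which it does not.

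\smallskip
\textbf{Step 5: the points of $\mathcal T$.} Suppose that $q\in\mathcal T$ and that $(p,T)$ is not a collision point. There is $c<\infty$ such that, on every bounded set and for large $j$,
\[
\dist_{\Sigma_j}(x,\Gamma_j)\le c\dist(x,\Gamma_j)\qquad\text{for }x\in\Sigma_j .
\]
Since $D'$ is tangent to $L$, there are points $y\in D'\setminus\{q\}$, arbitrarily close to $q$, with $c\,r(y)<|y-q|$. Fix one, and choose $x_j\in\Sigma_j$ with $x_j\to y$. Shortest paths in $\Sigma_j$ from $x_j$ to $\Gamma_j$ subconverge to a path from $y$ to $L$ of length at most $c\,r(y)$.

This path lies in $\overline S$. Indeed, Simon's monotonicity formula \cite{Si93} gives
\[
1\le C\Big(t^{-2}\Ha^2(\Sigma_j\cap B_t(x))+\int_{\Sigma_j\cap B_t(x)}|H|^2\Big)
\]
whenever $x\in\Sigma_j$ and $B_t(x)\cap\Gamma_j=\emptyset$. By \eqref{e:good}, every limit point of the $\Sigma_j$ in $X$ therefore belongs to $\spt\|V\|$.

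If $y$ is close enough to $q$, the path stays in the neighborhood where \eqref{e:star} holds, and it avoids $q$. But it joins $D'$ to $L\subset D^+$, and these two sets meet only at $q$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{thm:A}, either (a) holds with $k=0$, or (b) holds with $\mathcal T=\emptyset$. This is the first assertion. If $M$ is orientable, Theorem \ref{thm:B} excludes (b). So $V$ is a half-plane of multiplicity one, and $(p,T)$ is regular by (K4).
\end{proof}

\appendix
\section{Isolated singularities}

The following lemma is classical; compare \cite{Gu} and \cite[Section 4]{Il}. We include a proof of the form used above.

\begin{lemma}\label{lem:isolated}
Let $N$ be a shrinker without boundary, properly immersed in $B_s(q)\setminus\{q\}\subset\R^3$. Suppose that $\int_N|A|^2<\infty$ and $\Ha^2(N\cap B_t(q))\le\Lambda t^2$ for $t<s$. After decreasing $s$, the surface $N$ is transversal to the spheres centered at $q$ and is a finite union of annuli. For some $\alpha>0$,
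\[
|A|\le C|x-q|^{\alpha-1}.
\]
Near $q$, each annulus is a $d$-valued graph, for some $d\ge1$, over a punctured neighborhood of $q$ in its limiting tangent plane. If the annulus is embedded, then $d=1$. If $d=1$, it extends smoothly across $q$.
\end{lemma}

\begin{proof}
The curvature estimate of Choi--Schoen \cite{CS} gives $|x-q|\,|A|\to0$ as $x\to q$. By the area bound, $|N|$ has bounded mean curvature in the full ball, so its blow-ups at $q$ are cones. Hence the dilations of $N$ about $q$ subconverge smoothly, away from $q$, to planes through $q$. This gives the transversality and the decomposition into annuli. It also shows that the tangent plane is nearly constant on the intersection of an annulus with each small sphere, so each annulus is two-sided.

Fix an annulus, and let $e(t)$ be the integral of $|A|^2$ over its part in $B_t(q)$. Let $\ell(t)$ be the length of the Gauss image of its intersection with $\partial B_t(q)$. Then $\ell(t)\to0$ as $t\to0$, and $\ell(t)^2\le Cte'(t)$.

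By the isoperimetric inequality on the sphere, the integral of the Gauss curvature over the part in $B_t(q)$ is within $C\ell(t)^2$ of a multiple of $4\pi$. For small $t$ this multiple is zero, because $e(t)\to0$. Since $H$ is bounded, the Gauss equation gives
\[
e(t)\le Ct^2+Cte'(t).
\]
Integrating, we find $e(t)\le Ct^{2\alpha}$ for some $\alpha\in(0,1)$. A second application of \cite{CS} gives $|A|\le C|x-q|^{\alpha-1}$.

Thus the normal converges at $q$, and near $q$ the projection to the limiting plane is a finite covering of a punctured neighborhood. If its degree is $d\ge2$, the heights of two consecutive turns agree somewhere on each small circle, by the intermediate value theorem. So the annulus is not embedded. If $d=1$, the graph is a $C^{1,\alpha}$ weak solution of the shrinker equation across $q$, and hence it is smooth.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BK} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.
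\bibitem{Br} S. Brendle, \emph{Embedded self-similar shrinkers of genus 0}, Ann. of Math. 183 (2016).
\bibitem{CS} H. I. Choi and R. Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. 81 (1985).
\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).
\bibitem{Ed} N. Edelen, \emph{The free-boundary Brakke flow}, J. Reine Angew. Math. 758 (2020).
\bibitem{FG} R. Finn and D. Gilbarg, \emph{Asymptotic behavior and uniqueness of plane subsonic flows}, Comm. Pure Appl. Math. 10 (1957).
\bibitem{Ga} C. Gasparetto, \emph{Epsilon-regularity for the Brakke flow with boundary}, Anal. PDE 18 (2025).
\bibitem{Gu} R. Gulliver, \emph{Removability of singular points on surfaces of bounded mean curvature}, J. Differential Geom. 11 (1976).
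\bibitem{HS} R. Hardt and L. Simon, \emph{Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. 110 (1979).
\bibitem{HM} D. Hoffman and W. H. Meeks III, \emph{The strong halfspace theorem for minimal surfaces}, Invent. Math. 101 (1990).
\bibitem{Hu89} G. Huisken, \emph{Non-parametric mean curvature evolution with boundary conditions}, J. Differential Equations 77 (1989).
\bibitem{Hu90} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem{Hut} J. Hutchinson, \emph{Second fundamental form for varifolds and the existence of surfaces minimising curvature}, Indiana Univ. Math. J. 35 (1986).
\bibitem{Il} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint (1995), arXiv:2601.21133.
\bibitem{Sc} A. Scapin, \emph{On the existence of canonical multi-phase free boundary Brakke flows: a case study}, arXiv:2606.29906.
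\bibitem{Si83} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem{Si93} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993).
\bibitem{St} A. Stone, \emph{A boundary regularity theorem for mean curvature flow}, J. Differential Geom. 44 (1996).
\bibitem{ST} S. Stuvard and Y. Tonegawa, \emph{An existence theorem for Brakke flow with fixed boundary conditions}, Calc. Var. Partial Differential Equations 60 (2021).
\bibitem{SWX} A. Sun, Z. Wang and J. Xue, \emph{Multiplicity one for mean curvature flow of surfaces at the first singular time}, arXiv:2612.16874.
\bibitem{Ta} I. Tamanini, \emph{Boundaries of Caccioppoli sets with H\"older-continuous normal vector}, J. Reine Angew. Math. 334 (1982).
\bibitem{W05} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).
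\bibitem{W09} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009).
\bibitem{W21} B. White, \emph{Mean curvature flow with boundary}, Ars Inven. Anal. (2021).
\bibitem{W22} B. White, \emph{Boundary singularities in mean curvature flow and total curvature of minimal surface boundaries}, Comment. Math. Helv. 97 (2022).
\end{thebibliography}

\end{document}
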